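\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\HS}{\mathrm{HS}}

\title[Global solutions of the DSI equation]{Global solutions of the Davey--Stewartson I equation with arbitrary square integrable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Davey--Stewartson I (DSI) equation is shown to be globally well-posed in the scaling-critical space $L^2(\R^2)$, for data of any size, both signs of the nonlinearity, and prescribed mean flows at infinity. The solution is recovered from time-dependent scattering data through a triangular factorization, which positivity makes solvable at all times. Strichartz and bilinear estimates pass through this factorization and give exactly the half derivative needed to define the nonlinear term. If the flows at infinity vanish, every solution scatters. If they are stationary and decaying, every solution resolves in $L^2$ into a localized quasi-periodic wave, guided waves and free radiation. The same transform gives large-data local well-posedness in $L^2(\R^2)$ for a non-integrable elliptic--hyperbolic Davey--Stewartson family.
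\end{abstract}

\maketitle

\noindent{\sl Keywords\/}: Davey--Stewartson I equation; global solution; inverse scattering transform; critical regularity; dromion.

\smallskip
\noindent{\bf AMS Subject Classification 2020:} 35Q55; 37K15; 35P25; 35A01.

\tableofcontents

\section{Introduction}

This paper deals with global solutions of the Davey--Stewartson I (DSI) equation \cite{DS,DR}. In the characteristic coordinates of the mean flow it reads
\begin{equation}\label{ds}
iq_t+\Delta q+\big(a(t,x)+b(t,y)\big)q+\cN(q)=0,\qquad q|_{t=0}=q_0,
\end{equation}
where $(x,y)\in\R^2$, $\sigma=\pm1$, and
\[
\cN(q)=2\sigma(\p_xN_1+\p_yN_2)\,q,\qquad
N_1=\int_{-\infty}^y|q|^2dy',\qquad N_2=\int_{-\infty}^x|q|^2dx'.
\]
The real functions $a,b$ prescribe the mean flow at infinity. We always assume that $a,a_x,b,b_y$ are bounded on bounded time intervals. The equation describes packets of shallow-water waves with strong surface tension. Nonzero flows $a,b$ can support exponentially localized solutions, called dromions \cite{BLMP,FSa}.

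For $a=b=0$, equation \eqref{ds} is the integrable member $\gamma=0$ of the family
\begin{equation}\label{dsg}
iq_t+\Delta q+\cN(q)+\gamma|q|^2q=0,\qquad q|_{t=0}=q_0,\qquad \gamma\in\R .
\end{equation}
After a rotation and a change of amplitude, \eqref{dsg} is the elliptic--hyperbolic system \cite{GS}
\[
iu_t+\Delta u=c_1|u|^2u+c_2u\,\p_1\phi,\qquad (\p_1^2-\p_2^2)\phi=\p_1|u|^2,\qquad c_2\neq0,
\]
with a radiation condition on $\phi$. The scaling $q\mapsto\lambda q(\lambda^2t,\lambda x,\lambda y)$ shows that the critical space is $L^2(\R^2)$.

The term $\cN(q)$ loses a derivative, and the results obtained by PDE methods lie far above this space. Linares and Ponce \cite{LP} constructed local solutions for small data in weighted Sobolev spaces. Hayashi and Hirata \cite{HH} and Chihara \cite{Ch} obtained global solutions for small, smooth and localized data. Hayashi \cite{Ha} proved local existence for large data in $H^2$.

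Equation \eqref{ds} has a Lax pair \cite{AH}, whose spatial part is the hyperbolic system
\begin{equation}\label{lax}
\p_x\psi_1=\sigma q\psi_2,\qquad \p_y\psi_2=-\bar q\psi_1 .
\end{equation}
Nizhnik (see \cite{Ni}) solved the inverse problem for such systems with square integrable potentials by Volterra factorization, and applied it to integrable equations. Fokas and Santini \cite{FSa} found the evolution of the scattering data for nonzero $a,b$, and derived from it the emergence of dromions. Fokas and Sung \cite{FSu} proved global solvability for large Schwartz data. For the defocusing DSII equation, whose mean flow is elliptic and which loses no derivative, global well-posedness and scattering in $L^2$ are due to Nachman, Regev and Tataru \cite{NRT}. The focusing DSII equation has solutions that blow up \cite{Oz}. To our knowledge, the counterpart of the theorem of \cite{NRT} for DSI has remained open.

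Our aim is to prove it. We follow the scheme that Yang, Fan and Liu \cite{YFL} proposed for the modified Camassa--Holm equation on a nonzero background. One sets up an $L^2$ bijection between potentials and scattering data, and solves the inverse problem at each time by positivity. All bounds on the solution are then read off from the time-dependent inverse problem, in place of a priori estimates for the equation. No result of \cite{YFL} is used. For \eqref{ds} the scheme meets three obstacles.
\begin{itemize}
\item[1)] The scattering data form an operator, and the inverse map must be estimated for large data without weights. We write both transforms as ordinary differential equations in the Hilbert--Schmidt class. A factorization identity prevents their solutions from blowing up.
\item[2)] The product $q\,\p_xN_1$ is undefined for a general $q\in C(\R;L^2)$, so a bijection alone does not produce solutions. We show that $q$ and $N_1$ each gain half a derivative in $x$.
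\item[3)] As $t\to\infty$, bound and dispersing waves live on different scales, but remain coupled through the mean flow. We handle this by using that the transform depends only on the order and the measure of each coordinate axis.
\end{itemize}

We first say what a rough solution is. For a time interval $I$, let $\cH_1$ be the space of functions $f$ such that $\chi f\in L^2(\R_t\times\R_y;H^{1/2}(\R_x))$ for all test functions $\chi$ on the interior of $I\times\R^2$. Define $\cH_2$ by exchanging $x$ and $y$. For $f,g\in\cH_1$, the product $g\,\p_xf$ is the distribution
\[
\psi\longmapsto\iint\big(\p_x(\chi f),\psi g\big)_{H^{-1/2}\times H^{1/2}}\,dt\,dy,\qquad \chi=1\text{ near }\operatorname{supp}\psi ,
\]
where the pairing is bilinear. This distribution depends continuously on $(f,g)$. A \emph{weak solution} is a function $q\in C(I;L^2)$ with $q,N_1\in\cH_1$ and $q,N_2\in\cH_2$ that satisfies the equation in distributions.

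Our main result is the following.

\begin{theorem}\label{main}
Let $\sigma=\pm1$.
\begin{itemize}
\item[(i)] For $q_0\in H^1(\R^2)$, problem \eqref{ds} has exactly one solution in $C(\R;H^1)$.
\item[(ii)] For every $T>0$, the map $q_0\mapsto q$ has a unique continuous extension
\[
L^2(\R^2)\to C([-T,T];L^2)\cap L^4([-T,T]\times\R^2),
\]
which is Lipschitz on bounded sets. For every $q_0\in L^2$ the resulting $q$ is a global weak solution, and $\|q(t)\|_{L^2}=\|q_0\|_{L^2}$.
\item[(iii)] Each map $q_0\mapsto q(t)$ is a real-analytic diffeomorphism of $L^2$. For data of norm at most $m$,
\[
\sup_{t\in\R}\|q(t)-\tilde q(t)\|_{L^2}\le C(m)\|q_0-\tilde q_0\|_{L^2}.
\]
\item[(iv)] If $a=b=0$, then (ii) holds on the whole time axis, and $q_0\in H^k$ implies $q\in C(\R;H^k)$ for every $k\in\mathbb N$.
\end{itemize}
\end{theorem}

The proof rests on the following diagram, in which $\cS$ is the scattering map, $\cD$ is its range, and $U(t)$ is the propagator of $iF_t+\Delta F+(a+b)F=0$:
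\[
\begin{array}{ccc}
q_0\in L^2&\xrightarrow{\quad\cS\quad}&F_0\in\cD\\[3pt]
\downarrow&&\downarrow\\[3pt]
q(t)\in L^2&\xleftarrow{\ \ \cS^{-1}\ \ }&U(t)F_0\in\cD .
\end{array}
\]

To describe the long-time behavior, put $\LL_-=(-\infty,0)$, $\LL_0=\R$ and $\LL_+=(0,\infty)$. For $t>0$ define $J_t^\mu:L^2(\LL_\mu)\to L^2(\R)$ by
\[
J^0_tf(x)=1_{|x|<\sqrt t}\,f(x),\qquad
J^\pm_tf(x)=1_{\pm x>\sqrt t}\,\frac{e^{ix^2/4t}}{(2it)^{1/2}}f\Big(\frac x{2t}\Big).
\]
We write $S_1\boxtimes S_2$ for the operator acting as $S_1$ in $x$ and as $S_2$ in $y$, and $\cF$ for the unitary Fourier transform.

\begin{theorem}\label{asym}
Let $q_0\in L^2$ and let $q$ be the solution of Theorem \ref{main}.
\begin{itemize}
\item[(i)] If $a=b=0$, then $\|q(t)-e^{it\Delta}q_\pm\|_{L^2}\to0$ as $t\to\pm\infty$, where
\[
q_\pm=\cF^{\mp1}\cS^{-1}\cF^{\pm1}\cS(q_0).
\]
The maps $q_0\mapsto q_\pm$ are real-analytic diffeomorphisms of $L^2$.
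\item[(ii)] Let $a,b$ be independent of $t$, with $(1+|x|)a,\,(1+|y|)b\in L^1(\R)$. Let $\rho_1^2$ and $\rho_2^2$ be the sums of the squared normalized eigenfunctions of $-\p_x^2-a$ and $-\p_y^2-b$, respectively, with $\rho_j\ge0$. There are quasi-periodic functions $Q_{\mu\nu}:\R\to L^2(\LL_\mu\times\LL_\nu)$ such that
\[
\Big\|q(t)-\sum_{\mu,\nu\in\{-,0,+\}}(J^\mu_t\boxtimes J^\nu_t)Q_{\mu\nu}(t)\Big\|_{L^2}\to0\qquad(t\to+\infty).
\]
Their basic frequencies are the eigenvalues of these two operators. The four profiles with $\mu,\nu\ne0$ do not depend on $t$. The others satisfy
\begin{gather*}
|Q_{00}(t,x,y)|\le C\rho_1(x)\rho_2(y),\\
\|Q_{0\pm}(t,x,\cdot)\|_{L^2}\le C\rho_1(x),\qquad \|Q_{\pm0}(t,\cdot,y)\|_{L^2}\le C\rho_2(y).
\end{gather*}
\end{itemize}
\end{theorem}

The transform also removes the loss of derivatives when the equation is not integrable.

\begin{theorem}\label{pert}
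For every $m>0$ there is $\varepsilon(m)>0$ with the following property. Let $\gamma\in\R$ and let $I\ni0$ be an interval. Let $\mathcal O$ be the open set of $q_0\in L^2$ such that
\[
\|q_0\|_{L^2}<m,\qquad |\gamma|\,\|q^0\|_{L^4(I\times\R^2)}^2<\varepsilon(m),
\]
where $q^0$ solves \eqref{ds} with $a=b=0$. There is a Lipschitz map from $\mathcal O$ to $C_b(I;L^2)\cap L^4(I\times\R^2)$ that assigns to $q_0$ a weak solution $q$ of \eqref{dsg}. If $q_0\in\mathcal O\cap H^1$, then $q$ is the unique solution in $C(I;H^1)$. If $I=\R$, then $q$ scatters in $L^2$.
\end{theorem}

Thus \eqref{dsg} is locally well-posed for all $\gamma$ and all $L^2$ data. Since $\|q^0\|_{L^4(\R^3)}\le C(m)\|q_0\|_{L^2}$, it is globally well-posed for small data, and for data of any given size if $|\gamma|$ is small.

\begin{remark}
By Theorem \ref{main}(iii), every solution, and in particular every dromion, is Lyapunov stable in $L^2$ for fixed $a,b$. For $L^2$ data, uniqueness means that $q$ is the only limit of $H^1$ solutions with converging data. We do not assert uniqueness among all weak solutions.
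\end{remark}

\begin{remark}
The bijectivity of $\cS$ is a form of Nizhnik's theorem \cite{Ni}, and the factorization is of Gohberg--Krein type \cite{GK}. The linear evolution of the data is classical for smooth decaying solutions \cite{FSa,Ni}. We prove both facts in the form needed here. Our formula for $\cS$ is an operator-valued version of the substitution that linearizes the Eckhaus equation \cite{CD}. The idea of transferring Strichartz estimates through a pointwise bound comes from \cite{NRT}.
\end{remark}

Section \ref{s2} constructs the scattering map. Section \ref{s3} inverts it, computes the time evolution and proves space-time estimates. Global solutions are built in Section \ref{s4}. Section \ref{s5} establishes their regularity and completes the proof of Theorem \ref{main}. Theorems \ref{asym} and \ref{pert} are proved in Sections \ref{s6} and \ref{s7}.

\smallskip
\noindent{\bf Notations.}
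Let $H=L^2(\R_y)$. The symbol $\|\cdot\|$ stands for the norm of $H$, the norm of $L^2(\R^2)$, or the operator norm. For $f\in L^2(\R^2)$ we write $f(x)=f(x,\cdot)\in H$ and
\[
u_f(x)=\|f(x,\cdot)\|_{L^2},\qquad v_f(y)=\|f(\cdot,y)\|_{L^2}.
\]
Transposition is the map $f(x,y)\mapsto f(y,x)$. The Hilbert--Schmidt class on $H$ is $\HS$, and $g\otimes h$ is the operator with kernel $g(y)\overline{h(y')}$. The projection $\Pi$ on $\HS$ restricts a kernel to $y'<y$. Its range is a closed subalgebra, and $\Pi Z+(\Pi Z)^*=Z$ if $Z=Z^*$. Set
\[
\Gamma_f(x)=\int_{-\infty}^xf(x')\otimes f(x')\,dx',\qquad \Gamma_f=\Gamma_f(+\infty).
\]
These are nonnegative trace class operators. For isometries $S_1,S_2$,
\begin{equation}\label{cov}
\Gamma_{(S_1\boxtimes S_2)f}=S_2\Gamma_fS_2^* .
\end{equation}
The set of scattering data is the open set
\[
\cD=\{F\in L^2(\R^2):\ 1+\sigma\Gamma_F\ge c\ \text{ for some }c>0\}.
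\]
It is all of $L^2$ when $\sigma=1$. Differentials $D\cS(q)$ are real-linear, and their adjoints are taken for the real part of the inner product.

\section{Direct scattering transform}\label{s2}

Time is fixed in this section, and $q\in L^2(\R^2)$.

\subsection{The Jost operator}
Put $A(x)=\sigma\Pi(q(x)\otimes q(x))$, so that $\|A(x)\|_\HS\le u_q(x)^2$.

\begin{proposition}\label{jost}
The problem
\begin{equation}\label{L}
L_x=LA,\qquad L(-\infty)=1,
\end{equation}
has a unique solution. It is invertible, $L^{\pm1}-1\in C_b(\R;\Pi\,\HS)$, and $\|L^{\pm1}(x)\|\le e^{\|q\|^2}$.
\end{proposition}

\begin{proof}
Since $A\in L^1(\R;\Pi\,\HS)$, the unique solution is the Neumann series
\begin{equation}\label{neu}
L(x)=1+\sum_{n\ge1}\int_{x_1<\dots<x_n<x}A(x_1)\cdots A(x_n),
\end{equation}
whose $n$th term has $\HS$ norm at most $\|q\|^{2n}/n!$. The problem $K_x=-AK$, $K(-\infty)=1$, is solved in the same way. Then $(LK)_x=0$, so $LK=1$. As $L-1$ is compact, $K=L^{-1}$.
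\end{proof}

\subsection{Scattering map}
Define $F=\cS(q)$ by
\begin{equation}\label{S}
F(x)=L(x)q(x).
\end{equation}
To see the link with \eqref{lax}, take $h\in H$ and set $\psi_1=L^*h$ and $\psi_2=\int_y^\infty\bar q\psi_1\,dy'$. This is the solution of \eqref{lax} with $\psi_1=h$ at $x=-\infty$ and $\psi_2=0$ at $y=+\infty$. It satisfies $\psi_2(x,-\infty)=\int\overline{F(x,y)}h(y)\,dy$. Thus $\bar F$ is the kernel of the reflection operator.

\begin{proposition}\label{fact}
We have $F\in\cD$, $\ e^{-\|q\|^2}u_q\le u_F\le e^{\|q\|^2}u_q$, and
\begin{gather}
L(x)L(x)^*=1+\sigma\Gamma_F(x),\label{LL}\\
\sigma\|q\|^2=\log\det(1+\sigma\Gamma_F).\label{trace}
\end{gather}
For each $x$, the operator $L(x)$ is determined by $\Gamma_F(x)$.
\end{proposition}

\begin{proof}
The bounds on $u_F$ follow from Proposition \ref{jost}. Next,
\[
(LL^*)_x=L(A+A^*)L^*=\sigma F\otimes F,
\]
which gives \eqref{LL} and $1+\sigma\Gamma_F\ge e^{-2\|q\|^2}$. The function $\Gamma_F(x)$ is absolutely continuous in trace norm, and
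\[
\p_x\log\det(1+\sigma\Gamma_F(x))=\sigma\langle(LL^*)^{-1}F(x),F(x)\rangle=\sigma\|q(x)\|^2 .
\]
This proves \eqref{trace}. If two Jost operators satisfy $LL^*=\tilde L\tilde L^*$ at a point, then $\tilde L^{-1}L-1=(L^{-1}\tilde L-1)^*$. The kernel of this operator is supported both in $y'<y$ and in $y'>y$, so it vanishes.
\end{proof}

Inserting \eqref{neu} into \eqref{S} gives
\begin{equation}\label{series}
F(x,y)=q(x,y)+\sum_{n\ge1}\sigma^n\int q(x,y_n)\prod_{j=1}^nq(x_j,y_{j-1})\overline{q(x_j,y_j)}\,dx_jdy_j ,
\end{equation}
where the integral is over $x_1<\dots<x_n<x_{n+1}=x$ and $y_n<\dots<y_1<y_0=y$. The points
\[
(x_1,y_0),\ (x_1,y_1),\ (x_2,y_1),\ \dots,\ (x_{n+1},y_n),\ (x_{n+1},y_0)
\]
are the $2n+2$ successive vertices of a closed polygon. Each coordinate is shared by two adjacent vertices.

We need such integrals with an arbitrary vertex held fixed. Fix one vertex at $(x,y)$. Attach functions $f_1,\dots,f_{2n+1}$ to the other vertices in cyclic order, starting from the neighbor with abscissa $x$. Let $\Lambda(f_1,\dots,f_{2n+1})(x,y)$ be the integral of the modulus of their product over the $2n$ free coordinates, subject to the orderings above.

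\begin{lemma}\label{poly}
We have
\[
\Lambda(f_1,\dots,f_{2n+1})(x,y)\le u_{f_1}(x)\,v_{f_{2n+1}}(y)\prod_{j=2}^{2n}\|f_j\| .
\]
If all but at most two of the $|f_j|$ coincide, the right side may be divided by $\sqrt{(n-2)_+!}$.
\end{lemma}

\begin{proof}
Each free coordinate occurs exactly once in $f_1f_3\cdots f_{2n+1}$ and exactly once in $f_2f_4\cdots f_{2n}$. Apply the Cauchy--Schwarz inequality to these two products. The $n$ abscissas in the second product are ordered. If $k$ of its factors have the same modulus, the integral of its squared modulus therefore gains a factor $1/k!$.
\end{proof}

\begin{proposition}\label{prop}
The map $\cS:L^2\to\cD$ is real-analytic and Lipschitz on bounded sets, and
\begin{equation}\label{point}
|\cS(q)-q|(x,y)\le C(\|q\|)\,u_q(x)v_q(y).
\end{equation}
It commutes with transposition, and with multiplication by the indicator of a quadrant $(-\infty,x)\times(-\infty,y)$. It also commutes with the operators
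\begin{equation}\label{rep}
f\mapsto e^{i\alpha}\,(\theta')^{1/2}\,f\circ\theta
\end{equation}
acting in either variable. Here $\alpha$ is a real function, and $\theta$ is an increasing piecewise $C^1$ bijection of $\R$ with $\theta'>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{poly}, \eqref{series} is a series of bounded homogeneous polynomials with infinite radius of convergence, and \eqref{point} holds. Reading the chain of factors in \eqref{series} backwards exchanges the roles of $x$ and $y$. The claim on quadrants holds because all $x_j<x$ and all $y_j<y$ for $1\le j\le n$, while $x$ and $y$ each occur in a factor. Finally, each integration variable occurs in one factor $q$ and one factor $\bar q$, and each of $x,y$ occurs in a single factor $q$. The claim on \eqref{rep} follows by changing variables.
\end{proof}

By transposition, each estimate for the functions $u$ has a counterpart for the functions $v$.

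\section{Inverse scattering transform}\label{s3}

\subsection{Solvability of the inverse problem}

\begin{proposition}\label{inv}
The map $\cS:L^2\to\cD$ is a real-analytic diffeomorphism, and it restricts to a homeomorphism $H^k\to\cD\cap H^k$ for each $k\in\mathbb N$. If $1+\sigma\Gamma_F\ge c$ with $0<c\le1$, then $\|\cS^{-1}(F)\|\le c^{-1/2}\|F\|$. If $\|q\|,\|\tilde q\|\le m$, the corresponding data and Jost operators satisfy
\begin{gather}
\|q-\tilde q\|+\sup_x\|L^{-1}(x)-\tilde L^{-1}(x)\|\le C(m)\|F-\tilde F\|,\label{lip}\\
u_{q-\tilde q}\le C(m)\big(u_{F-\tilde F}+\|F-\tilde F\|\,u_F\big).\label{lipu}
\end{gather}
\end{proposition}

\begin{proof}
Given $F\in\cD$, consider the equation
\begin{equation}\label{ode}
L_x=\sigma L\,\Pi\big(L^{-1}F\otimes L^{-1}F\big),\qquad L(-\infty)=1,
\end{equation}
for invertible $L\in1+\HS$. On sets where $\|L^{\pm1}\|$ are bounded, the right side is bounded in $\HS$ by $Cu_F(x)^2$, and is Lipschitz in $L$ with constant $Cu_F(x)^2$. Since $u_F^2$ is integrable, there is a unique maximal solution starting from $-\infty$.

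This solution satisfies $(LL^*)_x=\sigma F\otimes F$. Hence
\[
c\le LL^*=1+\sigma\Gamma_F(x)\le1+\|F\|^2 .
\]
So $L^{\pm1}$ stay bounded and $L_x$ is integrable in $\HS$. At a finite endpoint $L$ would have an invertible limit, so the solution is global. Put $q=L^{-1}F$. Then $\|q\|\le c^{-1/2}\|F\|$, and \eqref{ode} becomes \eqref{L}. Thus $\cS(q)=F$. Conversely, the Jost operator of any preimage of $F$ solves \eqref{ode}, so the preimage is unique.

The integral form of \eqref{ode} is real-analytic in $(L-1,F)\in C_b(\R;\HS)\times L^2$. Its differential in $L$ is the identity plus a Volterra operator with integrable coefficient, and so is invertible. By the implicit function theorem, $\cS^{-1}$ is real-analytic.

For two potentials of norm at most $m$, the function $d=\|L-\tilde L\|_\HS$ satisfies
\[
d(x)\le C(m)\int_{-\infty}^x\big((u_F^2+u_{\tilde F}^2)\,d+(u_F+u_{\tilde F})\,u_{F-\tilde F}\big)dx' .
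\]
Gronwall's inequality gives $d\le C(m)\|F-\tilde F\|$. Now \eqref{lip} and \eqref{lipu} follow from
\[
q-\tilde q=\tilde L^{-1}(F-\tilde F)+(L^{-1}-\tilde L^{-1})F .
\]

Finally, $f\in H^k$ if and only if $h\mapsto f(\cdot+h)$ is a $C^k$ map from $\R^2$ to $L^2$. The maps $\cS^{\pm1}$ are smooth and commute with translations, so they preserve $H^k$. By the chain rule, $\p^\beta\cS(q)$ is a finite sum of terms $D^j\cS(q)[\p^{\beta_1}q,\dots,\p^{\beta_j}q]$ with $\sum\beta_l=\beta$. The same holds for $\cS^{-1}$. This gives continuity in $H^k$.
\end{proof}

\subsection{Time evolution}
We have $\sup_y|\p_xN_1|\le2u_qu_{q_x}$ and $\sup u_q^2\le2\|q\|\|q_x\|$, and similarly with $x,y$ exchanged. The polarized versions of these bounds show that $\cN$ is a continuous cubic map from $H^1$ to $L^2$.

\begin{lemma}\label{field}
For $q\in H^2$ and $W=a(x)+b(y)$ with $a,b$ real and bounded,
\begin{equation}\label{vf}
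D\cS(q)\big[i(\Delta q+Wq+\cN(q))\big]=i(\Delta+W)\cS(q).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $\cS(e^{isW}q)=e^{isW}\cS(q)$ at $s=0$ accounts for the terms with $W$. So let $W=0$. Both sides of \eqref{vf} are continuous from $H^2$ to $L^2$, so we may assume $q\in C_c^\infty$.

Regard $V_1=2\sigma\p_xN_1$, $V_2=2\sigma\p_yN_2$ and $V=V_1+V_2$ as multiplication operators on $H$ depending on $x$. A dot denotes the derivative in the direction $\dot q=i(\Delta q+Vq)$. Put
\begin{gather*}
r=i\dot q+q_{yy}=-q_{xx}-Vq,\qquad B=\sigma\Pi(q_x\otimes q-q\otimes q_x),\\
\delta Z=i\dot Z+[\p_y^2,Z].
\end{gather*}
Two integrations by parts in $Ah=\sigma q\int_{-\infty}^y\bar qh\,dy'$ give
\begin{equation}\label{dA}
\delta A=\sigma\Pi(r\otimes q-q\otimes r)+2\sigma\p_y|q|^2=-B_x-[V,A]+\p_xV_2 .
\end{equation}
This operator is bounded on $H$, and $A$ is bounded on $H^2(\R)$. So the derivation $\delta$ can be applied to \eqref{neu} term by term. It follows that $\delta L$ is bounded, vanishes for large negative $x$, and solves
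\begin{equation}\label{dL}
Z_x=ZA+L\,\delta A .
\end{equation}

Let $k=q(x,y)\overline{q(x,y')}$ and $\ell=N_1(x,y)-N_1(x,y')$. The operators $A^2$, $[A,B]$ and $[V_1,A]$ have kernels supported in $y'<y$. There they equal, respectively,
\[
k\ell,\qquad k\ell_x-k_x\ell,\qquad 2k\ell_x .
\]
Hence $[A,B]=[V_1,A]-(A^2)_x$. For $E=V_2-B-A^2$ we obtain from \eqref{dA}
\[
E_x+[A,E]=\p_xV_2-B_x-[V,A]=\delta A .
\]
Thus $LE$ also solves \eqref{dL} and vanishes for large negative $x$. Therefore $\delta L=LE$, and
\[
i\dot F+F_{yy}=L(Eq+r),\qquad F_{xx}=L(q_{xx}+2Aq_x+A_xq+A^2q).
\]
Adding these gives
\[
i\dot F+\Delta F=L\big((A_x-B)q+2Aq_x-V_1q\big).
\]
Since $A_x-B=2\sigma\Pi(q\otimes q_x)$, we have
\[
(A_x-B)q+2Aq_x=2\sigma q\int_{-\infty}^y(\bar q_xq+\bar qq_x)\,dy'=V_1q .
\]
So $\dot F=i\Delta F$, which is \eqref{vf}.
\end{proof}

\begin{proposition}\label{equiv}
Let $q\in C(I;H^1)$, $F=\cS(q)$, $W=a(t,x)+b(t,y)$ and $\gamma\in\R$. The following equations are equivalent:
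\begin{align}
q_t&=i(\Delta+W)q+i\cN(q)+i\gamma|q|^2q,\label{e1}\\
F_t&=i(\Delta+W)F+\gamma D\cS(q)[i|q|^2q].\label{e2}
\end{align}
\end{proposition}

\begin{proof}
We may take $I$ compact. Assume \eqref{e1}, and let $q_\epsilon$ be a spatial mollification of $q$. Then $q_\epsilon\in C(I;H^2)$ is absolutely continuous with values in $L^2$, and $q_\epsilon\to q$ in $C(I;H^1)$. Moreover,
\[
\p_tq_\epsilon=i(\Delta+W)q_\epsilon+i\cN(q_\epsilon)+r_\epsilon,\qquad r_\epsilon\to i\gamma|q|^2q\ \text{ in }L^1(I;L^2).
\]
The chain rule and \eqref{vf} give $\p_t\cS(q_\epsilon)=i(\Delta+W)\cS(q_\epsilon)+D\cS(q_\epsilon)r_\epsilon$. Letting $\epsilon\to0$ yields \eqref{e2}.

Conversely, assume \eqref{e2} and mollify $F$. For small $\epsilon$, the function $F_\epsilon$ takes values in $\cD$, and
\[
\p_tF_\epsilon=i(\Delta+W)F_\epsilon+s_\epsilon,\qquad s_\epsilon\to\gamma D\cS(q)[i|q|^2q]\ \text{ in }L^1(I;L^2).
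\]
The functions $p_\epsilon=\cS^{-1}(F_\epsilon)\in C(I;H^2)$ tend to $q$ in $C(I;H^1)$. By \eqref{vf},
\[
\p_tp_\epsilon=i(\Delta+W)p_\epsilon+i\cN(p_\epsilon)+D\cS(p_\epsilon)^{-1}s_\epsilon .
\]
The limit of this equation is \eqref{e1}.
\end{proof}

\subsection{Estimates on solutions of the inverse problem}
On a time interval $I$, set
\begin{align*}
\|f\|_Y&=\|f\|_{L^\infty_tL^2}+\|u_f\|_{L^8_tL^4_x\cap L^6_{t,x}}+\|v_f\|_{L^8_tL^4_y\cap L^6_{t,y}},\\
\|f\|_X&=\|f\|_Y+\|f\|_{L^4(I\times\R^2)} .
\end{align*}
H\"older's inequality gives
\begin{equation}\label{prod}
\|u_f(t,x)\,v_g(t,y)\|_X\lesssim\|f\|_Y\|g\|_Y .
\end{equation}
For a function $Z(t,x)$ with values in $\HS$, set
\[
\|Z\|_\cZ=\|Z\|_{L^3(I\times\R;\HS)}+\Big(\int_I\iint\frac{\|Z(t,x)-Z(t,x')\|_\HS^2}{|x-x'|^2}\,dx\,dx'dt\Big)^{1/2}.
\]
Let $\cV$ be the Banach space of $F\in C(I;L^2)$ for which $w(t)=e^{-it\Delta}F(t)$ satisfies
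\[
\|F\|_\cV=\sup_t\|w(t)\|+\sup_{t_0<\dots<t_n}\Big(\sum_k\|w(t_k)-w(t_{k-1})\|^{4/3}\Big)^{3/4}<\infty .
\]
No constant in the next two lemmas depends on $I$.

\begin{lemma}\label{lin}
We have $\|F\|_X\lesssim\|F\|_\cV$ and $\|F\otimes G\|_\cZ\lesssim\|F\|_\cV\|G\|_\cV$.
\end{lemma}

\begin{proof}
Consider first free waves $F=e^{it\Delta}F_0$ and $G=e^{it\Delta}G_0$. The $L^4$ bound is the two-dimensional Strichartz estimate. The unitary factor $e^{it\p_y^2}$ changes neither $u_F$ nor $\|F\otimes G\|_\cZ$. The bounds on $u_F$ therefore follow from Minkowski's inequality and the one-dimensional Strichartz estimates with exponents $(8,4)$ and $(6,6)$; see \cite{Ca}. The same holds for $v_F$. The $L^3$ bound follows from $\|F\otimes G\|_\HS=u_Fu_G$. For the remaining term we use the identity of Ozawa and Tsutsumi \cite{OT},
\[
\big\||\p_x|^{1/2}\big(e^{it\p_x^2}f\cdot\overline{e^{it\p_x^2}g}\big)\big\|_{L^2(\R^2)}=c\|f\|_{L^2(\R)}\|g\|_{L^2(\R)} .
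\]
Apply it to $f=F_0(\cdot,y)$ and $g=G_0(\cdot,y')$, square, and integrate in $y,y'$.

For the general case we use the embedding $V^{4/3}\subset U^2$ of \cite[Section 2]{HHK}. It states that each $F\in\cV$ is a sum $\sum c_jF_j$ with $\sum|c_j|\lesssim\|F\|_\cV$. Here each $F_j$ has the form $\sum_k1_{I_k}(t)e^{it\Delta}\phi_k$, with disjoint intervals $I_k$ and $\sum\|\phi_k\|^2\le1$. All our time exponents are at least $2$. So the estimates pass from free waves to the $F_j$, and then to $F$ and $G$ by summation.
\end{proof}

We say that $F\in\cV$ has \emph{size $R$} if it takes values in $\cD$, $\|F\|_\cV\le R$, and $q=\cS^{-1}(F)$ satisfies $\sup_t\|q(t)\|\le R$.

\begin{lemma}\label{est}
If $F,\tilde F$ have size $R$, then
\begin{gather}
\|q-\tilde q\|_X\le C(R)\|F-\tilde F\|_\cV,\label{X1}\\
\|(D\cS(q)-D\cS(\tilde q))^*g\|_X\le C(R)\|F-\tilde F\|_\cV\|g\|_X .\label{X2}
\end{gather}
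\end{lemma}

\begin{proof}
By \eqref{lip}, \eqref{lipu}, its transpose and Lemma \ref{lin},
\[
\|q-\tilde q\|_Y\le C(R)\|F-\tilde F\|_\cV .
\]
Comparing with zero shows that $p=|q|+|\tilde q|$ satisfies $\|p\|_Y\le C(R)$.

Expand $(F-q)-(\tilde F-\tilde q)$ by \eqref{series} and telescope. The part of order $n$ is bounded by $2n+1$ expressions $\Lambda$, each with one entry $q-\tilde q$ and all other entries $p$. By Lemma \ref{poly} and \eqref{prod}, the $X$ norm of the whole sum is at most
\[
C\sum_{n\ge1}\frac{(2n+1)\|p\|_Y^{2n}}{\sqrt{(n-2)_+!}}\,\|q-\tilde q\|_Y .
\]
This proves \eqref{X1}.

Pairing \eqref{series} with $g$ attaches $g$ to the last vertex of the polygon. So the part of order $n$ of $D\cS(q)^*g$ is a sum of $2n+1$ polygon integrals, each with one of the other vertices held fixed. After telescoping, the part of order $n$ of the difference in \eqref{X2} is bounded by $2n(2n+1)$ expressions $\Lambda$. Each has one entry $g$, one entry $q-\tilde q$, and all other entries $p$. The same summation proves \eqref{X2}.
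\end{proof}

\section{Existence of global solutions}\label{s4}

Let $U_1(t)$ and $U_2(t)$ be the propagators from time $0$ of $if_t+f_{xx}+af=0$ and $ig_t+g_{yy}+bg=0$. The potentials are real and act boundedly on $L^2(\R)$ and $H^1(\R)$. Hence $U(t)=U_1(t)\boxtimes U_2(t)$ is unitary on $L^2(\R^2)$, and strongly continuous on both $L^2$ and $H^1$.

\begin{lemma}\label{glob}
For $q_0\in L^2$ the formula
\begin{equation}\label{sol}
q(t)=\cS^{-1}\big(U(t)\cS(q_0)\big)
\end{equation}
defines $q\in C(\R;L^2)$ with $\|q(t)\|=\|q_0\|$. If $q_0\in H^1$, then $q$ is the unique solution of \eqref{ds} in $C(\R;H^1)$. If $I\ni0$ and $\omega=\|a+b\|_{L^1(I;L^\infty)}<\infty$, then for data of norm at most $m$,
\begin{equation}\label{XL}
\|q-\tilde q\|_X+\|\cS(q)-\cS(\tilde q)\|_\cV\le C(m,\omega)\|q_0-\tilde q_0\| .
\end{equation}
\end{lemma}

\begin{proof}
Put $F(t)=U(t)\cS(q_0)$. By \eqref{cov}, the spectrum of $\Gamma_{F(t)}$, with multiplicities, does not depend on $t$. So $F(t)\in\cD$ for all $t$, and Proposition \ref{inv} defines $q(t)$. Its norm is constant by \eqref{trace}.

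If $q_0\in H^1$, then $F$ and $q$ belong to $C(\R;H^1)$. By Proposition \ref{equiv} with $\gamma=0$, the function $q$ solves \eqref{ds}. By the same proposition, the transform of any solution in $C(\R;H^1)$ solves the linear equation, and so equals $F$.

For any $G_0\in L^2$, the total variation of $e^{-it\Delta}U(t)G_0$ on $I$ is at most $\omega\|G_0\|$. Hence $\|U(\cdot)G_0\|_\cV\le(1+\omega)\|G_0\|$. Now \eqref{XL} follows from Proposition \ref{prop} and \eqref{X1}.
\end{proof}

\section{Regularity}\label{s5}

It remains to show that \eqref{sol} satisfies the equation when $q_0$ is only in $L^2$.

\subsection{Gain of half a derivative}
For a function $K(t,x)$ with values in the bounded operators on $H$, absolutely continuous in $x$, put
\[
\|K\|_\cK=\sup_{t,x}\|K(t,x)\|+\|K_x\|_{L^3(I\times\R)} .
\]

\begin{lemma}\label{mult}
We have $\|KZ\|_\cZ+\|ZK^*\|_\cZ\lesssim\|K\|_\cK\|Z\|_\cZ$.
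\end{lemma}

\begin{proof}
By taking adjoints it suffices to treat $KZ$. The $L^3$ bound is immediate. Let $k=\sup\|K\|$, and let $\kappa(t,\cdot)$ be the uncentered Hardy--Littlewood maximal function of $\|K_x(t,\cdot)\|$. Then $\|K(x)-K(x')\|\le\min(2k,|x-x'|\kappa(x))$, so
\[
\int\frac{\|K(x)-K(x')\|^2}{|x-x'|^2}\,dx'\le8k\kappa(x).
\]
Write
\[
(KZ)(x)-(KZ)(x')=K(x')\big(Z(x)-Z(x')\big)+\big(K(x)-K(x')\big)Z(x).
\]
The first term contributes at most $k^2\|Z\|_\cZ^2$ to the triple integral in the definition of $\cZ$. The second contributes at most
\[
8k\iint\kappa\,\|Z\|_\HS^2\,dx\,dt\le8k\|\kappa\|_{L^3}\|Z\|_{L^3}^2 .
\]
The maximal theorem in $L^3$ completes the proof.
\end{proof}

\begin{lemma}\label{reg}
If $F$ has size $R$, then $q,N_1\in\cH_1$ and $q,N_2\in\cH_2$. If $F_n$ have size $R$ and $F_n\to F$ in $\cV$, then $\cN(q_n)\to\cN(q)$ in distributions.
\end{lemma}

\begin{proof}
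Let $F,\tilde F$ have size $R$, and put $K=L^{-1}$. We have $K_x=-AK$ and $\|A-\tilde A\|\le u_{q-\tilde q}(u_q+u_{\tilde q})$. So \eqref{lip} and the $L^6$ part of \eqref{X1} give
\[
\|K\|_\cK\le C(R),\qquad \|K-\tilde K\|_\cK\le C(R)\|F-\tilde F\|_\cV .
\]
For $G\in\cV$ we have $q\otimes G=K(F\otimes G)$, and also $q\otimes q=K(F\otimes F)K^*$. Lemmas \ref{lin} and \ref{mult} now yield
\begin{align}
\|(q-\tilde q)\otimes G\|_\cZ&\le C(R)\|F-\tilde F\|_\cV\|G\|_\cV,\label{b1}\\
\|q\otimes q-\tilde q\otimes\tilde q\|_\cZ&\le C(R)\|F-\tilde F\|_\cV .\label{b2}
\end{align}

In \eqref{b1} take $G=\chi(t,x)h(y)$, where $\chi,h$ are real test functions and $\|h\|=1$. Together with \eqref{lip}, this bounds $\chi(q-\tilde q)$ in $L^2_{t,y}H^{1/2}_x$ by $C(R,\chi)\|F-\tilde F\|_\cV$.

Next let $Z=q\otimes q-\tilde q\otimes\tilde q$. Then
\[
(N_1-\tilde N_1)(x,y)=\operatorname{tr}\big(1_{(-\infty,y)}Z(x)\big).
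\]
The operators $Z(x)$ and $Z(x)-Z(x')$ have rank at most four, so their trace norms are at most twice their $\HS$ norms. Thus \eqref{b2} bounds $N_1-\tilde N_1$ in $L^3_{t,x}\cap L^2_t\dot H^{1/2}_x$, uniformly in $y$.

Taking $\tilde F=0$ shows that $q,N_1\in\cH_1$. The difference bounds show that they depend continuously on $F$. The assertions for $\cH_2$ follow by transposition. The convergence of $\cN(q_n)$ follows from the continuity of the product defined in the introduction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{glob} gives (i), the Lipschitz extension in (ii), and conservation of the norm. The extension is unique because $H^1$ is dense in $L^2$.

Let $q_0\in L^2$, and let $q_n$ be $H^1$ solutions whose data tend to $q_0$ in $L^2$. By \eqref{XL}, on each bounded interval $q_n\to q$ in $C(I;L^2)$ and $\cS(q_n)\to\cS(q)$ in $\cV$, with bounded sizes. Lemma \ref{reg} allows us to pass to the limit in \eqref{ds}. Hence $q$ is a weak solution.

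Part (iii) follows from \eqref{sol} and Propositions \ref{prop} and \ref{inv}, because $U(t)$ is unitary and maps $\cD$ onto itself. If $a=b=0$, then \eqref{XL} holds with $I=\R$ and $\omega=0$, and each of the three maps in \eqref{sol} preserves $H^k$ continuously. This proves (iv).
\end{proof}

\section{Long-time behavior}\label{s6}

\subsection{Scattering}

\begin{lemma}\label{scat}
Let $q(t)$ be bounded in $L^2$, and suppose that $e^{-it\Delta}\cS(q(t))\to F_\pm$ in $L^2$ as $t\to\pm\infty$. Then $F_\pm\in\cD$ and $\|q(t)-e^{it\Delta}q_\pm\|\to0$, where $q_\pm=\cF^{\mp1}\cS^{-1}(\cF^{\pm1}F_\pm)$.
\end{lemma}

\begin{proof}
The operators $1+\sigma\Gamma_{\cS(q(t))}$ have a uniform positive lower bound. By \eqref{cov}, $F_\pm$ and $\cF^{\pm1}F_\pm$ therefore belong to $\cD$. For $z\in\R^2$ put
\[
M_tf(z)=(2it)^{-1}e^{i|z|^2/4t}f(z/2|t|).
\]
The formula for the free Schr\"odinger kernel shows that $e^{it\Delta}-M_t\cF^{\pm1}\to0$ strongly as $t\to\pm\infty$. The unitary operator $M_t$ is a product of operators \eqref{rep}, so it commutes with $\cS$. Hence
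\[
\cS(q(t))-\cS(M_t\cF^{\pm1}q_\pm)=\cS(q(t))-M_t\cF^{\pm1}F_\pm\to0 .
\]
By \eqref{lip}, $q(t)-M_t\cF^{\pm1}q_\pm\to0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}(i)]
Apply Lemma \ref{scat} with $F_\pm=\cS(q_0)$. The maps $q_0\mapsto q_\pm$ are diffeomorphisms by Proposition \ref{inv}, since $\cF\cD=\cD$.
\end{proof}

\subsection{Resolution for stationary flows}
Let $\LL$ be the disjoint union of $\LL_-$, $\LL_0$ and $\LL_+$, placed in this order and equipped with Lebesgue measure. The series \eqref{series} defines a map $\cS_\LL$ on $L^2(\LL^2)$. Map the three components increasingly onto three consecutive intervals that fill $\R$ up to two points. The change of variables \eqref{rep} then conjugates $\cS_\LL$ to $\cS$. So the results of Section \ref{s2} and the $L^2$ assertions of Proposition \ref{inv} hold for $\cS_\LL$.

\begin{proof}[Proof of Theorem \ref{asym}(ii)]
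We recall the spectral theory of $-\p_x^2-a$ when $(1+|x|)a\in L^1$; see \cite[Chapter 5]{Ya}. There are finitely many eigenvalues, and the eigenfunctions decay exponentially. There is no singular continuous spectrum, and the wave operators exist and are complete. Thus, if $P_1$ is the projection onto the eigenfunctions,
\[
U_1(t)f=U_1(t)P_1f+e^{it\p_x^2}f_++o_{L^2}(1)\qquad(t\to+\infty),
\]
where $f_+$ is linear in $f$ and $\|f_+\|=\|f-P_1f\|$. Define an isometry from $L^2(\R)$ to $L^2(\LL)$ by
\[
\Theta_1(t)f=\big(\cF f_+|_{\LL_-},\ U_1(t)P_1f,\ \cF f_+|_{\LL_+}\big),
\]
and define $\Theta_2(t)$ in the same way from $b$. Let $J_t:L^2(\LL)\to L^2(\R)$ be the contraction with components $J_t^\mu$. The asymptotics of the free evolution give $U_j(t)-J_t\Theta_j(t)\to0$ strongly. Testing on product functions and using density, we obtain
\begin{equation}\label{linres}
\cS(q(t))-(J_t\boxtimes J_t)G(t)\to0,\qquad G(t)=(\Theta_1(t)\boxtimes\Theta_2(t))\cS(q_0).
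\end{equation}

By \eqref{cov} and \eqref{trace}, $Q(t)=\cS_\LL^{-1}(G(t))$ is defined and $\|Q(t)\|=\|q_0\|$. Time enters $G$ only through the finitely many phases $e^{-it\lambda}$, where $\lambda$ is an eigenvalue. Arbitrary values of these phases also give admissible data. So $Q$ is the restriction of a continuous function on a torus to a linear flow. In particular it is quasi-periodic and has precompact range. Let $Q_{\mu\nu}$ be its restriction to $\LL_\mu\times\LL_\nu$.

The operator $J_t$ first restricts a function to
\[
\Omega_t=\big(-\infty,-\tfrac1{2\sqrt t}\big)\sqcup\big(-\sqrt t,\sqrt t\big)\sqcup\big(\tfrac1{2\sqrt t},\infty\big)\subset\LL ,
\]
and then carries it to $\R$ by an increasing change of variables of the form \eqref{rep}. Therefore \eqref{series} gives
\[
\cS\big((J_t\boxtimes J_t)Q(t)\big)=(J_t\boxtimes J_t)\,\cS_\LL\big(1_{\Omega_t\times\Omega_t}Q(t)\big).
\]
By precompactness, $1_{\Omega_t\times\Omega_t}Q(t)-Q(t)\to0$. So the right side is $(J_t\boxtimes J_t)G(t)+o(1)$, which equals $\cS(q(t))+o(1)$ by \eqref{linres}. Now \eqref{lip} gives $q(t)-(J_t\boxtimes J_t)Q(t)\to0$, which is the stated resolution.

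Next, $G(t)$ is obtained from $G(0)$ by applying $1\oplus U_1(t)\oplus1$ in $x$ and $1\oplus U_2(t)\oplus1$ in $y$. For $x\in\LL_\pm$, the first operation changes neither $G(x)$ nor $\Gamma_G(x)$. By the last assertion of Proposition \ref{fact}, it does not change $Q(x)$. By transposition, the second operation does not change $Q(\cdot,y)$ for $y\in\LL_\pm$. Hence the four profiles with $\mu,\nu\neq0$ are constant in time.

Finally, for $x,y\in\LL_0$, expansion in eigenfunctions gives
\[
u_G(x)\le\|G\|\rho_1(x),\qquad v_G(y)\le\|G\|\rho_2(y),\qquad |G(x,y)|\le\|G\|\rho_1(x)\rho_2(y).
\]
The bounds on the remaining profiles follow from $u_Q\le Cu_G$, $v_Q\le Cv_G$ and \eqref{point}.
\end{proof}

\begin{remark}
Suppose that each operator has exactly one eigenvalue, and put $I_j(s)=\int_{-\infty}^s\rho_j^2$. Applying \eqref{trace} to quadrants gives $\sigma|Q_{00}|^2=\p_x\p_y\log\tau$, where $\tau(x,y)$ is the determinant for the truncated data. Each of $I_1(x)$ and $I_2(y)$ enters $\tau$ through a rank-one perturbation. So $\tau=d_0+d_1I_1+d_2I_2+d_3I_1I_2$ with constants $d_j$, and
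\[
|Q_{00}|=|d_0d_3-d_1d_2|^{1/2}\,\rho_1(x)\rho_2(y)/\tau .
\]
This is the dromion profile of \cite{BLMP,FSa}.
\end{remark}

\section{The non-integrable equation}\label{s7}

Let $a=b=0$. We solve \eqref{e2} by contraction in $\cV$. For $F$ of size $R$ and $q=\cS^{-1}(F)$, define $\Phi(F)(t)=e^{it\Delta}w(t)$ by
\[
\operatorname{Re}\langle w(t),g\rangle=\operatorname{Re}\int_0^t\!\!\int_{\R^2}i|q|^2q\ \overline{D\cS(q)^*[e^{is\Delta}g]}\,dx\,dy\,ds,\qquad g\in L^2 .
\]
When $q\in C(I;H^1)$, this is the Duhamel integral of $D\cS(q)[i|q|^2q]\in C(I;L^2)$. In that case \eqref{e2} is equivalent to
\begin{equation}\label{fix}
F=e^{it\Delta}\cS(q_0)+\gamma\Phi(F).
\end{equation}

\begin{lemma}\label{duh}
If $F,\tilde F$ have size $R$, then, with $L^4=L^4(I\times\R^2)$,
\begin{gather*}
\|\Phi(F)\|_\cV\le C(R)\|q\|_{L^4}^3,\\
\|\Phi(F)-\Phi(\tilde F)\|_\cV\le C(R)\big(\|q\|_{L^4}^2+\|\tilde q\|_{L^4}^2\big)\|F-\tilde F\|_\cV .
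\end{gather*}
\end{lemma}

\begin{proof}
Since $D\cS(0)=1$, Lemma \ref{lin} and \eqref{X2} give $\|D\cS(q)^*[e^{is\Delta}g]\|_{L^4}\le C(R)\|g\|$. Put $f=|q|^2q$, $\tilde f=|\tilde q|^2\tilde q$ and $\Sigma=[t',t]\times\R^2$. By H\"older's inequality,
\[
\|w(t)-w(t')\|\le C(R)\|f\|_{L^{4/3}(\Sigma)} .
\]
By \eqref{X2}, the corresponding increment of $w-\tilde w$ has norm at most
\[
C(R)\big(\|f-\tilde f\|_{L^{4/3}(\Sigma)}+\|F-\tilde F\|_\cV\|f\|_{L^{4/3}(\Sigma)}\big).
\]
Raise these bounds to the power $4/3$ and sum over a partition. Then apply \eqref{X1}, which also gives $\|q\|_{L^4}\le C(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pert}]
The set $\mathcal O$ is open by Theorem \ref{main}(iv). Let $q_0\in\mathcal O$, $F^0=e^{it\Delta}\cS(q_0)$ and $\eta=\|q^0\|_{L^4}$. Then $\eta\le C(m)$ and $1+\sigma\Gamma_{F^0(t)}\ge e^{-2m^2}$. We have
\[
\|\Gamma_F-\Gamma_{F^0}\|\le(\|F\|+\|F^0\|)\|F-F^0\| .
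\]
So Proposition \ref{inv} provides $r(m)>0$ and $R(m)$ such that every $F$ in the ball
\[
\|F-F^0\|_\cV\le\min(\eta,r(m))
\]
has size $R(m)$. On this ball $\|q\|_{L^4}\le C(m)\eta$ by \eqref{X1}. By Lemma \ref{duh}, $\gamma\Phi$ is bounded there by $C(m)\varepsilon\eta$ and has Lipschitz constant $C(m)\varepsilon$. If $\varepsilon=\varepsilon(m)$ is small, \eqref{fix} has a unique solution in the ball.

For two data in $\mathcal O$, Lemma \ref{duh} gives
\[
\|F-\tilde F\|_\cV\le\|\cS(q_0)-\cS(\tilde q_0)\|+C(m)\varepsilon\|F-\tilde F\|_\cV .
\]
Thus $F\in\cV$, and by \eqref{X1} also $q\in X$, are Lipschitz functions of $q_0$.

Let $q_0\in\mathcal O\cap H^1$. The construction commutes with translations, so the spatial difference quotients of $F$ are bounded in $\cV$. Hence $\nabla e^{-it\Delta}F(t)$ is bounded in $L^2$ and has finite $4/3$-variation. It therefore has strong one-sided limits at each time. These limits agree with its value because $F\in C(I;L^2)$. So $F,q\in C(I;H^1)$, and $q$ solves \eqref{dsg} by Proposition \ref{equiv}.

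Conversely, the transform of any solution in $C(I;H^1)$ satisfies \eqref{fix} and has finite size on compact intervals. On short intervals its potential has small $L^4$ norm. By Lemma \ref{duh}, two such solutions that agree at one time agree near that time, and hence on all of $I$.

For general $q_0\in\mathcal O$, approximation by $H^1$ data and Lemma \ref{reg} show that $q$ is a weak solution. If $I=\R$, then $e^{-it\Delta}F(t)$ has limits as $t\to\pm\infty$, because it has finite $4/3$-variation. Lemma \ref{scat} then shows that $q$ scatters.
\end{proof}

\end{document}
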